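\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\li}{\operatorname{li}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sv}{\mathsf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Closed geodesics with an error term]{An exponential error term for closed geodesics on rank one manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on a closed smooth rank one manifold of nonpositive curvature, or more generally without focal points, the number of free homotopy classes of closed geodesics of length at most $t$ is $\li(e^{ht})+O(e^{(h-\delta)t})$. Here $h$ is the topological entropy and $\delta>0$. There is no restriction on the dimension or on the singular set.

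We also obtain a zero-free strip for the zeta function.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Manifolds of rank one}
Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension at least two. We assume that it has \textbf{no focal points}: a nonzero Jacobi field $Y$ with $Y(0)=0$ satisfies $(|Y|^2)'>0$ at all positive times. This holds whenever the curvature is nonpositive. A geodesic, or a vector tangent to it, is \textbf{regular} if it carries no nonzero perpendicular parallel Jacobi field, and \textbf{singular} otherwise. We also assume that $M$ has \textbf{rank one}, which means that a regular geodesic exists.

Such a manifold may contain flat strips and flat tori. Its geodesic flow need not be Anosov, and its fundamental group need not be hyperbolic.

\subsection{Statement of the result}
Let $P_t$ be the number of free homotopy classes of oriented loops that contain a closed geodesic of length at most $t$. Let $h$ be the topological entropy of the geodesic flow, and let $\li(x)=\int_2^x du/\log u$. We prove in Theorem \ref{main} that for some $\delta>0$
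\begin{equation}\label{goal}
P_t=\li(e^{ht})+O\big(e^{(h-\delta)t}\big).
\end{equation}
In particular $P_t$ has the full asymptotic expansion
\[
P_t=\frac{e^{ht}}{ht}\Big(1+\frac{1}{ht}+\frac{2!}{(ht)^2}+\cdots\Big).
\]

\begin{remark}
The constant $\delta$ has to depend on the metric. On a hyperbolic surface $h=1$, and a Laplace eigenvalue $s(1-s)$ with $3/4<s<1$ contributes a term $\li(e^{st})$ to $P_t$. Already in genus two, $s$ can be arbitrarily close to $1$ (\cite{Bus}). Our proof gives no explicit value of $\delta$.
\end{remark}

\subsection{Outline of the proof}
In Section \ref{geometry} we code all but exponentially few closed geodesics by words in a countable alphabet. In Section \ref{twist} we attach to each word a matrix function, its \emph{twist}, which is a mixed second derivative of the distance. A word produces cancellation at frequency $b$ if its twist has size about $1/|b|$ and is \emph{tame}, that is, comparable with its own higher derivatives.

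The main point is to find many tame words at this prescribed size, which is done in Section \ref{measure}. As a word grows, the value of its twist along a given geodesic decreases at a bounded average rate. The $C^{k+1}$ norm of the twist decreases much faster at every stage that is not tame, so tame stages are frequent. At each of them there is a definite probability that the geodesic lands where the twist is comparable with that norm. Hence the norm rarely runs far ahead of the value, and rarely jumps over the level $1/|b|$. Section \ref{counting} turns this into a spectral estimate and then into \eqref{goal}.

\section{History}

\subsection{Margulis' asymptotics in rank one}
G.~A.~Margulis proved $P_t\sim e^{ht}/(ht)$ in negative curvature (\cite{Mar}). For rank one and nonpositive curvature, G.~Knieper estimated $P_t$ and proved that the measure of maximal entropy is unique (\cite{Kni1}, \cite{Kni2}). Margulis' formula in this setting is the main theorem of R.~Gunesch's preprint \cite{Gun}. R.~Ricks published a proof which covers rank one locally CAT(0) spaces (\cite{Ric}). V.~Climenhaga, G.~Knieper and K.~War obtained the formula for a class of manifolds without conjugate points (\cite{CKW}), and W.~Wu obtained it for rank one manifolds without focal points (\cite{Wu}). These results give no rate of convergence.

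\subsection{Error terms for Anosov flows}
In constant curvature, error terms go back to H.~Huber and A.~Selberg (see \cite{Bus}). M.~Pollicott and R.~Sharp proved \eqref{goal} for negatively curved surfaces (\cite{PoSh}), using the estimates of D.~Dolgopyat (\cite{Dol}). In higher dimensions it was proved under a pinching condition by P.~Giulietti, C.~Liverani and M.~Pollicott (\cite{GLP}), and under a condition on Pesin sets by L.~Stoyanov (\cite{Sto1}). Stoyanov's preprint \cite{Sto2} treats all contact Anosov flows. M.~Tsujii and Z.~Zhang treated smooth mixing Anosov flows in dimension three (\cite{TsZh}).

All of these results assume uniform hyperbolicity, and we do not use them. We know of no earlier error term for general rank one manifolds, even for nonpositively curved surfaces.

\subsection{Origin of the methods}
The coding is an inducing scheme in the spirit of L.-S.~Young (\cite{You}). Its base is built like the nice sets of J.~Rivera-Letelier (\cite{Riv}). Estimates for generating functions by diagonal dominance are familiar from twist maps (\cite{AMB}).

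The cancellation mechanism is Dolgopyat's; versions for countable alphabets are in \cite{BaVa} and \cite{AGY}. Working at dynamically defined scales and gaining only at a positive proportion of times are ideas of \cite{Sto1} and \cite{TsZh}. Using high smoothness to obtain polynomial-like behavior goes back to Y.~Yomdin (\cite{Yom}), and a tameness property of this kind is central in \cite{TsZh}. The passage from operators to counting follows \cite{PoSh}. The main new ingredient is Proposition \ref{good}.

\section{Geometry and dynamics without focal points}\label{geometry}

The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Review of asymptotic geometry}
Write $M=X/\Gamma$, where $X$ is the universal cover, and let $\phi^t$ be the geodesic flow. For a base point $o\in X$, to be chosen below, let $\angle$ denote the angle seen from $o$, and put $|g|=d(o,go)$ for $g\in\Gamma$. We use the following known facts. For (F1) and (F2) see \cite{OSu} and \cite[Section 2]{LWW}; for (F3) and (F4) see \cite{Ebe} and \cite{Esch}; for (F5) see \cite{Kni1}, \cite{Kni2} and \cite{LWW}.

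\begin{itemize}
\item[(F1)] The compactification $\overline X=X\cup\partial X$ is a closed ball. Each $x\in X$ is joined to each $p\in\overline X\setminus\{x\}$ by a unique geodesic, whose initial vector $\sv(x,p)$ is continuous in $(x,p)$. The map $\sv(o,\cdot)$ identifies $\partial X$ with $S_oX$. The functions $\beta_p(x)=d(x,p)-d(o,p)$ extend continuously to $p\in\overline X$ and have gradient $-\sv(x,p)$.
\item[(F2)] The distance between asymptotic rays is nonincreasing. Two geodesics with the same endpoints bound a flat strip.
\item[(F3)] If $1\le d(x,p)<\infty$, the Hessian of $\beta_p$ at $x$ lies between $I(\sv(x,p))$ and $C$. Here $I(\sv)\ge0$ is the Hessian of the Busemann function of $\sv$. It is continuous in $\sv$, and $I(\sv)+I(-\sv)$ is positive definite on $\sv^\perp$ exactly when $\sv$ is regular.
\item[(F4)] There is a positive increasing function $\varphi$, tending to infinity, such that perpendicular Jacobi fields with $Y(0)=0$ and $|Y'(0)|=1$ satisfy $\varphi(t)\le|Y(t)|\le e^{Ct}$ for $t\ge1$. (Each $|Y|$ increases to infinity, and Dini's theorem gives uniformity. In nonpositive curvature $\varphi(t)=t$.)
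\item[(F5)] The measure of maximal entropy is unique and has full support. The number of primitive regular closed geodesics has exponential growth rate $h>0$.
\end{itemize}
By (F4), for $t\ge1$,
\begin{equation}\label{angle}
\angle(x,y)\le d(x,y)/\varphi(t)\quad\text{if } d(o,x)\ge t+1,\ d(x,y)\le1 .
\end{equation}

\begin{lemma}[Few geodesics avoid an open set]\label{gap}
Let $U\subset SX$ be open, nonempty and $\Gamma$-invariant. There is $h_0\in(h/2,h)$ with the following property. For every $D$, only $O(e^{h_0t})$ elements $g\in\Gamma$ admit a geodesic segment of length at most $t$ from $B(o,D)$ to $B(go,D)$ whose tangent vectors avoid $U$.
\end{lemma}
\begin{proof}
Fix a small $\epsilon>0$. Among the vectors of $SM$ whose orbit avoids $U/\Gamma$ during $[0,m]$, choose a maximal $(m,\epsilon)$-separated set $E_m$ for $\phi^1$. Lifting orbits shows that the segments with length in $[m,m+1)$ account for $O(\#E_m)$ elements $g$.

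By \cite[Lemma 4.5.2]{KaHa}, some limit $\nu$ of the orbit averages over $E_m$ is $\phi^1$-invariant and has entropy at least $\limsup\frac1m\log\#E_m$. The flow-invariant measure $\int_0^1\phi^t_*\nu\,dt$ has the same entropy and vanishes on $U/\Gamma$. By (F5) this entropy is less than $h$.
\end{proof}

\subsection{A cross-section}
Regular vectors form an open set by (F3), and regular closed geodesics are countable by (F2). So we can fix a regular vector $\sv_0$ whose orbit in $SM$ is not periodic. Let $o$ be its base point. Choose $\lambda\in(0,1)$ with $I(\sv_0)+I(-\sv_0)\ge2\lambda$ on $\sv_0^\perp$.

For small $r>0$ put $\rho=40r/\lambda\le1/4$. Let $\Sigma$ be the image under $\exp_o$ of the closed $\rho$-ball in $\sv_0^\perp$, and use that ball as coordinates on $\Sigma$. Define
\begin{align*}
V^\pm&=\{p\in\overline X: d(o,p)\ge2,\ \angle(p,\pm\sv_0)\le10r\},\\
D^\pm(r')&=\{\xi\in\partial X:\angle(\xi,\pm\sv_0)<r'\},\\
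\Gamma(r')&=\{g\ne1:\angle(go,\sv_0)\le r',\ \angle(g^{-1}o,-\sv_0)\le r'\}.
\end{align*}

\begin{lemma}\label{cross}
Let $r$ be small, $p\in V^-$ and $q\in V^+$. Then $\beta_p+\beta_q-\frac\lambda2|\cdot|^2$ is convex on $\Sigma$. There is a unique geodesic from $p$ to $q$. It meets $\Sigma$ exactly once, at the interior point $z(p,q)$ where $\beta_p+\beta_q$ is minimal. The map $z$ is continuous, and the tangent vector at $z(p,q)$ tends to $\sv_0$ uniformly as $r\to0$.
\end{lemma}
\begin{proof}
As $r\to0$ we have $\sv(x,p)\to-\sv_0$ and $\sv(x,q)\to\sv_0$ uniformly for $x\in\Sigma$, and the Christoffel symbols of normal coordinates tend to zero on $\Sigma$. So (F3) gives the convexity for $p,q\in X$, and it persists in the limit.

The gradient of $(\beta_p+\beta_q)|_\Sigma$ at $o$ has norm at most $20r$. Hence the unique minimum point $z$ satisfies $|z|\le\rho/2$. A point $x\in\Sigma$ is critical exactly when $\sv(x,p)=-\sv(x,q)$, that is, when it lies on a geodesic from $p$ to $q$. This geodesic is regular, so it is unique by (F2). Continuity follows from uniqueness of the minimum.
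\end{proof}

\begin{lemma}[Returns are long]\label{return}
Fix a large $T$. For all sufficiently small $r$ the following hold.
\begin{itemize}
\item[(a)] If $g\in\Gamma(9r)$, then $|g|\ge T$ and $g^{\pm1}(V^\pm\cup\Sigma)\subset V^\pm$. Every point of $g^{\pm1}(V^\pm\cup\Sigma)$ has distance at least $|g|-\rho$ from $o$, and makes an angle at most $\rho/\varphi(|g|-1)\le r/10$ with $g^{\pm1}o$.
\item[(b)] Let $r'\le5r$ and $g\neq1$. Suppose that the pair of endpoints of a geodesic lies in $D^-(r')\times D^+(r')$ and in the $g$-translate of this set. Then its crossing times with $\Sigma$ and $g\Sigma$ differ by at least $T$. If $g\Sigma$ is crossed later, then $g\in\Gamma(r'+r)$.
\end{itemize}
\end{lemma}
\begin{proof}
If one of the two lower bounds by $T$ failed along a sequence $r\to0$, a single $g\ne1$ would occur infinitely often. In the limit $g\sv_0=\phi^t\sv_0$ for some $t$, and $\sv_0$ would be periodic.

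In (a), the geodesic from $g^{-1}o$ to a point $q\in V^+\cup\Sigma$ meets $\Sigma$. So the geodesic from $o$ to $gq$ meets $g\Sigma$, and \eqref{angle} applies. The case of $g^{-1}$ is symmetric.

In (b), let $\eta,\xi$ be the backward and forward endpoints. By (F2), the ray from $o$ to $\xi$ passes within $2\rho$ of $go$, and the ray from $go$ to $\eta$ passes within $2\rho$ of $o$. Apply \eqref{angle} again.
\end{proof}

We fix $T$ and $r$ from now on. One more requirement on the size of $T$ appears in Section \ref{generating}.

\subsection{A rectangle with the Markov property}

\begin{lemma}\label{nice}
There are open sets $B^\pm\supset D^\pm(r)$ of $\partial X$, with closures in $D^\pm(2r)$, such that for every $g\in\Gamma(3r)$ the set $g^{\pm1}B^\pm$ is either contained in $B^\pm$ or disjoint from it.
\end{lemma}
\begin{proof}
By symmetry it suffices to construct $B^+$. By Lemma \ref{return}(a), the monoid $\Gamma'$ generated by $\Gamma(3r)$ lies in $\{1\}\cup\Gamma(4r)$. Let $B^+$ be the connected component of $\bigcup_{g\in\Gamma'}gD^+(r)$ containing $D^+(r)$. For $g\in\Gamma'$, the set $gB^+$ is a connected subset of the same union. This gives the dichotomy.

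To bound $B^+$ we prove a claim. \emph{Let $\eta\in\partial X$, and let $E\subset\Gamma$ be finite, with $g^{-1}\eta\in D^-(5r)$ for all $g\in E$. Suppose that $\bigcup_{g\in E}gD^+(r)$ is connected. If $g_0$ minimizes $\beta_\eta(go)$ over $E$, then this union lies in $g_0D^+(3r/2)$.}

We use induction on $\#E$, and may assume $g_0=1$. Each component of $\bigcup_{g\in E\setminus\{1\}}gD^+(r)$ contains a point $\xi\in D^+(r)$. By induction it lies in $g_1D^+(3r/2)$ for some $g_1\in E\setminus\{1\}$. Lemma \ref{return}(b) applies to $g_1$ and the geodesic from $\eta$ to $\xi$. On this geodesic $\beta_\eta$ is an arclength parameter, so minimality forces $g_1\Sigma$ to be crossed after $\Sigma$. Thus $g_1\in\Gamma(6r)$, and $g_1D^+(3r/2)$ has diameter at most $r/5$. The claim follows.

Let $\eta_0$ be the backward endpoint of $\sv_0$. For $g\in\Gamma'\setminus\{1\}$ we have $g^{-1}\eta_0\in D^-(5r)$. Also $\beta_{\eta_0}(go)\ge|g|-2\rho>0$, because the geodesic from $\eta_0$ to $go$ crosses $\Sigma$. Applied to finite chains starting at $D^+(r)$, the claim gives $B^+\subset D^+(3r/2)$.
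\end{proof}

\begin{defn}
Put $\cR=B^-\times B^+$. A geodesic \textbf{passes} $g\in\Gamma$ if its pair of endpoints lies in $g\cR$. It does so at the time when it crosses $g\Sigma$. Let $U$ be the set of vectors $\sv$ such that, for some $g$, the geodesic of $\sv$ passes $g$ and the base point lies in the open ball $B(go,1)$. Let
\[
S=\{g\in\Gamma(3r): gB^+\subset B^+,\ g^{-1}B^-\subset B^-\}.
\]
\end{defn}
The set $U$ is open, $\Gamma$-invariant and consists of regular vectors. We let $h_0$ be the constant of Lemma \ref{gap} for this set.

\begin{lemma}[Words]\label{words}
\begin{itemize}
\item[(a)] $S$ is a free semigroup on an alphabet $\cA$. We have $|uv|\ge|u|+|v|-1$ for $u,v\in S$, and $\sum_{a\in\cA}e^{-s|a|}<\infty$ for $s>h_0$.
\item[(b)] Every neighborhood in $\overline X$ of a point of $B^\pm$ contains $w^{\pm1}V^\pm$ for some $w\in S$.
\end{itemize}
\end{lemma}
\begin{proof}
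If a geodesic passes $1$ and later $g$, then $g\in S$ by Lemmas \ref{return}(b) and \ref{nice}. Conversely, if $g\in S$, then $\cR\cap g\cR=B^-\times gB^+$. The geodesics with these endpoints pass $g$ after $1$, since $g^{-1}\notin\Gamma(3r)$. Hence $S$ is a semigroup. The inequality for $|uv|$ holds because the segment from $u^{-1}o$ to $vo$ meets $\Sigma$. It shows that $S$ is generated by the set $\cA$ of elements which are not products of two elements of $S$.

Let $w=a_1\cdots a_m$ with $a_i\in\cA$. A geodesic with endpoints in $B^-\times wB^+$ passes $1,a_1,a_1a_2,\dots,w$ in this order. It passes nothing in between, for that would split a letter. So the factorization is unique. For $m=1$, the segment between the two crossings avoids $U$, apart from pieces of length $2$ at its ends. Lemma \ref{gap} now gives the convergence.

For (b), let $B'\subset B^+$ be open and nonempty. By Poincar\'e recurrence for the Liouville measure, some geodesic with endpoints $(\eta,\xi)\in B^-\times B'$ passes infinitely many $w\in S$. The sets $wV^+$ converge to $\xi$ by Lemma \ref{return}(a). The case of $B^-$ is symmetric.
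\end{proof}

We call the elements of $S$ \textbf{words} and write $\#w$ for the number of letters of $w$. For $\omega\in\Omega=\cA^{\mathbb N}$, the nested sets $\omega_1\cdots\omega_mV^+$ shrink to a point $\xi_\omega\in\overline{B^+}$, and $\xi_{w\omega}=w\xi_\omega$. In particular $w\in S$ fixes the point $\xi_{www\cdots}$, and symmetrically a point of $\overline{B^-}$. The geodesic joining these two points is the unique axis of $w$. Let $\ell(w)$ be the translation length, and define
\[
Z_m(s)=\sum_{\#w=m}e^{-s\ell(w)},\qquad \zeta(s)=\prod_\gamma\big(1-e^{-s\ell(\gamma)}\big)^{-1}.
\]
Here $\gamma$ runs over the oriented primitive regular closed geodesics, and $\ell(\gamma)$ is the length.

\begin{lemma}[Words count closed geodesics]\label{coding}
The Dirichlet series $\log\zeta(s)-\sum_{m\ge1}Z_m(s)/m$, with equal exponents collected, converges absolutely for $\re s>h_0$. Only $O(e^{h_0t})$ homotopy classes contain a singular closed geodesic of length at most $t$.
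\end{lemma}
\begin{proof}
By Lemma \ref{gap}, only $O(e^{h_0t})$ classes contain a closed geodesic of length at most $t$ that avoids $U/\Gamma$. This includes the singular ones. The same bound holds for the words with $\ell(w)\le t$ whose axis avoids $U$. We show that all other terms cancel.

Suppose that the axis of $w\in S$ passes some element. By periodicity it then passes some $g$ after crossing $\Sigma$, and $g\in\Gamma(3r)$ by Lemma \ref{return}(b). The open set $gB^+$ contains the forward endpoint, so it meets $\overline{B^+}$ and hence $B^+$. Thus the forward endpoint lies in $gB^+\subset B^+$. Symmetrically the backward endpoint lies in $B^-$. So the axis passes $1$.

Now let $\gamma$ be a primitive closed geodesic meeting $U/\Gamma$, and take a lift that passes $1$. The generator of its stabilizer that translates forward is a word $w=a_1\cdots a_m$. The lift passes exactly the elements $w^ja_1\cdots a_i$ with $j\in\mathbb Z$, $0\le i<m$. So exactly $m$ lifts of $\gamma$ pass $1$, and they are the axes of the cyclic rotations of $w$. The words whose axis projects to $\gamma$ are therefore the positive powers of these $m$ rotations. They contribute $\sum_{j\ge1}e^{-sj\ell(\gamma)}/j$ to $\sum_{m'} Z_{m'}/m'$, which is the contribution of $\gamma$ to $\log\zeta$.
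\end{proof}

\section{The twist of a word}\label{twist}

\subsection{Generating functions}\label{generating}
\begin{defn}
For $w\in S$ and $y,x\in\Sigma$ let $F_w(y,x)=d(y,wx)$. The \textbf{twist} of $w$ is the matrix function $\Theta_w=\partial_1\partial_2F_w$. Put $N(w)=\sup\|\Theta_w\|$, and $N(\emptyset)=1$ for the empty word.
\end{defn}
The segment from $y$ to $wx$ is almost perpendicular to both discs. Up to the resulting projections, $-\Theta_w$ is the map sending the final value of a perpendicular Jacobi field with $Y(0)=0$ to $Y'(0)$. Hence (F4) gives the first two of the bounds
\begin{equation}\label{basic}
\|\Theta_w\|\le \frac{2}{\varphi(|w|-1)},\qquad \|\Theta_w^{-1}\|\le e^{C|w|},\qquad \|F_w\|_{C^m}\le e^{C(m)|w|}.
\end{equation}
The third follows from the inverse function theorem applied to the exponential map. Indeed, the derivatives of $\phi^t$ of each fixed order grow at most exponentially in $t$, and (F4) bounds the inverse of the differential.

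For $u,v\in S$, Lemma \ref{cross} shows that $F_{uv}(y,x)=\min_z\,(F_u(y,z)+F_v(z,x))$, with the minimum attained at $z=z(u^{-1}y,vx)$. At that point $Q=\partial_2^2F_u+\partial_1^2F_v$ satisfies $\lambda\le Q\le C$. Implicit differentiation gives
\begin{equation}\label{product}
\Theta_{uv}(y,x)=\Theta_u(y,z)\,\partial_xz=(\partial_yz)^{\mathsf T}\,\Theta_v(z,x)=-\Theta_uQ^{-1}\Theta_v .
\end{equation}
Put $\theta=e^{-4}$. We take $T$ so large that $N(a)\le\lambda\theta$ for all letters $a$. Then
\begin{equation}\label{contract}
N(uWv)\le\theta^{\#u+\#v}N(W),
\end{equation}
where any of the three words may be empty.

\begin{lemma}\label{difference}
Let $E_W(y,x)=F_W(y,x)-F_W(y,o)-F_W(o,x)+F_W(o,o)$. For $W\in S$, $p\in V^-\cap X$ and $q\in V^+$,
\[
\beta_{Wq}(p)-\beta_{Wo}(p)=E_W\big(z(p,Wo),z(W^{-1}o,q)\big)+O(N(W)^2).
\]
In particular the left side is $O(N(W))$.
\end{lemma}
\begin{proof}
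By continuity we may assume $q\in X$. The geodesic from $p$ to $Wq$ crosses $\Sigma$ and then $W\Sigma$. So $d(p,Wq)+|W|$ is the minimum over $y,x\in\Sigma$ of
\[
\big[d(p,y)+d(y,Wo)\big]+\big[d(W^{-1}o,x)+d(x,q)\big]+E_W(y,x).
\]
The two brackets have Hessian at least $\lambda$. Their minima are $d(p,Wo)$ and $d(o,Wq)$, attained at the two points in the statement. The function $E_W$ and its gradient are $O(N(W))$. So evaluating at these two points gives the minimum up to $O(N(W)^2)$.
\end{proof}

\subsection{Higher derivatives}
Let $k\ge2$ be an integer. It will be specified in the proof of Proposition \ref{good}.

\begin{defn}
Put $H(W)=\|\Theta_W\|_{C^{k+1}}$. The \textbf{core} of $W$ consists of the points $\big(z(\eta,W\xi),z(W^{-1}\eta,\xi)\big)$ with $(\eta,\xi)\in\overline\cR$. Let $J(W)$ be the largest norm of a derivative of $\Theta_W$ of order $0,\dots,k$ at a point of the core. We call $W$ \textbf{$K$-tame} if $H(W)\le KJ(W)$.
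\end{defn}
Note that $N(W)\le H(W)$ and $J(W)\le H(W)$. Position $i$ of a word $a_1\cdots a_m$ is the gap after $a_i$, where $0\le i\le m$. Given $\varepsilon>0$, we call it \textbf{$R$-mild} if $|a_j|\le R+\varepsilon|j-i|$ for all $j$.

\begin{lemma}[Decay of the higher derivatives]\label{smooth}
There are $C_k\ge1$ and $\varepsilon\in(0,1/C_k]$, depending on $k$, such that the following hold for all $R\ge1$.
\begin{itemize}
\item[(a)] If position $0$ of $W$ is $R$-mild, then $H(W)\le e^{C_kR}$.
\item[(b)] If $\#u=\#v=l\ge1$ and both ends of $W$ are $R$-mild positions of $uWv$, then
\[
H(uWv)\le e^{C_kR}\big(J(W)+e^{-kl}H(W)\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Constants in this proof may depend on $k$. Let $w=a_1\cdots a_m$. The segment from $y$ to $wx$ crosses $a_1\cdots a_i\Sigma$ at a point $a_1\cdots a_ix_i$, where $x_i=x_i(y,x)$, $x_0=y$ and $x_m=x$. We first show that at an $R$-mild position $i_0$,
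\begin{equation}\label{crossing}
|\partial^\alpha x_{i_0}|\le e^{CR-\min(i_0,m-i_0)}\qquad(1\le|\alpha|\le k+2).
\end{equation}

Put $R_i=R+\varepsilon|i-i_0|$ and $d_i=\min(i,m-i)$. We prove by induction on $j=|\alpha|$ that $|\partial^\alpha x_i|\le e^{B_jR_i-d_i}$ for all $i$. The constants $B_j$ will not depend on $\varepsilon$, and we require $\varepsilon B_j\le1$. For $0<i<m$, apply $\partial^\alpha$ to
\[
\partial_2F_{a_i}(x_{i-1},x_i)+\partial_1F_{a_{i+1}}(x_i,x_{i+1})=0 .
\]
The coefficient of $\partial^\alpha x_i$ is at least $\lambda$, and those of $\partial^\alpha x_{i\pm1}$ have norm at most $\lambda\theta$. Every other term is a derivative of $F_{a_i}$ or $F_{a_{i+1}}$, multiplied by a nonempty product of lower order derivatives of $x_{i-1},x_i,x_{i+1}$. By \eqref{basic} and induction,
\[
|\partial^\alpha x_i|\le\theta\big(|\partial^\alpha x_{i-1}|+|\partial^\alpha x_{i+1}|\big)+e^{B'R_i-d_i},
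\]
with $B'$ determined by the earlier steps. Take $B_j=B'+1$, and let $\Xi$ be the maximum over $i$ of $|\partial^\alpha x_i|/e^{B_jR_i-d_i}$. If it is attained at $i=0$ or $i=m$, then $\Xi\le1$. Otherwise $\Xi\le2\theta e^2\Xi+e^{-1}$, because neighboring weights differ by a factor at most $e^2$. Again $\Xi\le1$. This proves \eqref{crossing}.

Part (a) follows from \eqref{crossing} and $\Theta_W=\Theta_{a_1}(y,x_1)\,\partial_xx_1$.

For (b), let $\Psi(y,x)=(y',x')$ be the crossing points at the two ends of $W$ in the word $uWv$. Let $\hat x$ be the crossing point at the end of $W$ in the word $Wv$. By \eqref{product},
\[
\Theta_{uWv}(y,x)=(\partial_yy')^{\mathsf T}\ \Theta_W(\Psi(y,x))\ (\partial_2\hat x)(y',x).
\]
By \eqref{crossing}, the outer factors have $C^{k+1}$ norm at most $e^{CR}$. Moreover the derivatives of $\Psi$ of orders $1,\dots,k+1$ and the diameter of its image are at most $\epsilon=e^{CR-l}$. This image contains a core point, given by any geodesic with endpoints in $u^{-1}B^-\times WvB^+$. Taylor expansion at that point shows that, on the image,
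\[
\|\partial^\alpha\Theta_W\|\le C\big(J(W)+\epsilon^{k+1-|\alpha|}H(W)\big)\qquad(|\alpha|\le k+1).
\]
In the chain rule for $\Theta_W\circ\Psi$, the term $\partial^\alpha\Theta_W$ is multiplied by $|\alpha|$ derivatives of $\Psi$, hence by at most $\epsilon^{|\alpha|}$. This gives (b). Finally we decrease $\varepsilon$ so that $C_k\varepsilon\le1$.
\end{proof}

\subsection{Tame words}
\begin{lemma}[Tame words are nondegenerate]\label{tame}
For every $K$ there are a finite set $\cF\subset S$ and constants $c_0>0$, $n_0$ with the following property. To each $K$-tame word $W$ with $\#W\ge n_0$ one can assign $u,u',v,v'\in\cF$ such that, for all
\[
p\in u^{-1}V^-,\quad p'\in u'^{-1}V^-,\quad q\in vV^+,\quad q'\in v'V^+,
\]
we have
\begin{itemize}
\item[(a)] $\big\|\Theta_W\big(z(p,Wq),z(W^{-1}p,q)\big)\big\|\ge c_0H(W)$;
\item[(b)] $|\beta_{Wq}(p)-\beta_{Wq}(p')-\beta_{Wq'}(p)+\beta_{Wq'}(p')|\ge c_0H(W)$ if $p,p'\in X$.
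\end{itemize}
\end{lemma}
\begin{proof}
Otherwise there are $K$-tame words $W_m$ with $\#W_m\to\infty$ such that every fixed choice of $u,u',v,v',c_0$ fails for all large $m$. Pass to a subsequence along which
\[
\Theta_{W_m}/H(W_m)\to\Theta\ \text{ in }C^k,\qquad W_mo\to\xi_*,\qquad W_m^{-1}o\to\eta_* .
\]
Then $E_{W_m}/H(W_m)$ converges in $C^k$ to a function $E$ with $\partial_1\partial_2E=\Theta$. By Lemma \ref{return}(a), $W_mV^+\to\xi_*$ and $W_m^{-1}V^-\to\eta_*$ uniformly.

The maps $z(\cdot,\xi_*)$ on $B^-$ and $z(\eta_*,\cdot)$ on $B^+$ are continuous. They are injective by (F1). By invariance of domain, the set
\[
O=z(B^-,\xi_*)\times z(\eta_*,B^+)
\]
is open in $\Sigma\times\Sigma$. The cores of the $W_m$ accumulate only in $\overline O$. By tameness, some derivative of $\Theta$ of order at most $k$ is nonzero at a point of $\overline O$. Hence $\Theta(y,x)\ne0$ for some $(y,x)\in O$. Consequently there is $(y',x')\in O$ with
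\[
E(y,x)-E(y',x)-E(y,x')+E(y',x')\ne0 .
\]

The points $y,y',x,x'$ come from points $\eta,\eta'\in B^-$ and $\xi,\xi'\in B^+$. By Lemma \ref{words}(b), choose $u,u',v,v'$ so that $u^{-1}V^-$, $u'^{-1}V^-$, $vV^+$, $v'V^+$ lie in small neighborhoods of these four points. For some $c_0>0$ and all large $m$, (a) then holds by continuity of $z$. So does (b), by Lemma \ref{difference} and $N(W_m)^2/H(W_m)\to0$. This is a contradiction.
\end{proof}

\section{The Gibbs measure on words}\label{measure}

\subsection{Transfer operators}
For distinct $\omega,\omega'\in\Omega$ with longest common prefix $W$, put $D(\omega,\omega')=N(W)$. By \eqref{contract} this is a metric, $D(\omega,\omega')\le\theta^{\#W}$, and $D(u\omega,u\omega')\le\theta^{\#u}D(\omega,\omega')$. Define $\sigma(w,\omega)=\beta_{\xi_\omega}(w^{-1}o)$. Then
\[
\sigma(uv,\omega)=\sigma(u,v\omega)+\sigma(v,\omega),\qquad \sigma(w,www\cdots)=\ell(w).
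\]
Lemmas \ref{cross} and \ref{difference} give, for all words $w$ and a constant $C_1\ge1$,
\begin{equation}\label{sigma}
\big|\sigma(w,\omega)-|w|\big|\le1,\qquad |\sigma(w,\omega)-\sigma(w,\omega')|\le C_1D(\omega,\omega').
\end{equation}

Let $\cH$ be the Banach space of bounded functions on $\Omega$ that are Lipschitz for the metric $\theta^{\#W}$. The operators
\[
L_sf(\omega)=\sum_{a\in\cA}e^{-s\sigma(a,\omega)}f(a\omega)
\]
on $\cH$ depend holomorphically on $s$ for $\re s>h_0$. For real $s>h_0$ we apply the Ruelle--Perron--Frobenius theorem for summable H\"older potentials on a countable full shift (\cite[Chapter 2]{MaUr}). It says that $L_s$ has a simple eigenvalue $\Lambda(s)>0$, with an eigenfunction bounded away from zero, and that the rest of the spectrum lies in a smaller disc.

Thus $Z_m(s)\asymp\sum_{\#w=m}e^{-s|w|}\asymp\Lambda(s)^m$ for real $s$, and $\Lambda$ is analytic with $\Lambda'<0$. By Lemma \ref{coding} and (F5), $\sum Z_m(s)/m$ converges for $s>h$ and diverges for $h_0<s<h$. Hence $\Lambda(h)=1$.

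The eigenfunction $\psi=\lim L_h^m1$ is $D$-Lipschitz by \eqref{sigma}. Put
\[
p_w(\omega)=e^{-h\sigma(w,\omega)}\frac{\psi(w\omega)}{\psi(\omega)},\qquad \cL_bf=\psi^{-1}L_{h+ib}(\psi f).
\]
Then
\[
\cL_b^mf(\omega)=\sum_{\#w=m}p_w(\omega)e^{-ib\sigma(w,\omega)}f(w\omega),\qquad\cL_01=1,
\]
and the functions $\log p_w$ are uniformly $D$-Lipschitz. Let $\mu$ be the probability measure fixed by $\cL_0^*$. It is shift-invariant, and the cylinder $[w]$ has measure $\mu[w]\asymp e^{-h|w|}$. By Lemma \ref{words}(a), this has the following consequence.

\begin{itemize}
\item[(P1)] Given the letters in any finite block of places, the conditional probability that the places immediately after it spell $w$ is $\asymp e^{-h|w|}$. The same holds for the places immediately before it, if there are at least $\#w$ of them.
\end{itemize}
We will use two standard large deviation bounds.
\begin{itemize}
\item[(P2)] For every $\epsilon>0$ there are $A,c>0$ such that, for all $n$, outside a set of measure $e^{-cn}$,
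\[
\sum_{m\le4n,\ |\omega_m|>A}|\omega_m|\le\epsilon n .
\]
\item[(P3)] Suppose that trials are made in succession, each succeeding with conditional probability at least $p$ given everything revealed before it. The probability that at least $x$ trials are made and fewer than $px/2$ succeed is at most $e^{-px/8}$.
\end{itemize}
Here (P3) is Chernoff's bound. For (P2), fix $0<\alpha<h-h_0$. By (P1) and Lemma \ref{words}(a), the expectation of $\exp(\alpha|\omega_m|\mathbf 1_{|\omega_m|>A})$ given the earlier letters tends to $1$ uniformly as $A\to\infty$. Now apply Markov's inequality.

\subsection{Tame words of prescribed size}
Write $W_{ij}=\omega_{i+1}\cdots\omega_j$.

\begin{prop}[Good words are frequent]\label{good}
There are constants $k$, $K$ and $c,c_1>0$ such that the following holds for all large $|b|$. Put $n=\lceil\log|b|\rceil$, and take $n_0$ from Lemma \ref{tame}. Call a word $W$ \textbf{good} if it is $K$-tame, $\#W\ge n_0$, and
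\[
c_1\le|b|N(W)\le1/(2C_1).
\]
Then, for $\omega$ outside a set of measure $e^{-cn}$, there are at least $cn$ indices $j$ such that $W_{ij}$ is good for some $i\in[n,3n]$.
\end{prop}
\begin{proof}
All indices lie in $[1,4n]$. The constants will be chosen in the order
\[
c_2,\quad A_1,\quad k,\quad A_2,\quad l_0,\quad K,\quad L,\quad\delta_1,
\]
and $|b|$ is large in terms of all of them.

\emph{Step 1: matched pairs.} The geodesic from the backward endpoint of $\sv_0$ to $\xi_\omega$ crosses $\omega_1\cdots\omega_i\Sigma$ at a point $\omega_1\cdots\omega_ix_i$. Put
\[
\tau(i,j)=\|\Theta_{W_{ij}}(x_i,x_j)\|,\qquad\tau(i,i)=1 .
\]
By \eqref{basic} and \eqref{product}, there is $C_2$ such that adding a letter $a$ at either end multiplies $\tau$ by a factor between $e^{-C_2|a|}$ and $\theta$.

Let $\delta_1\in(0,1)$. For $n\le i\le2n$, let $j(i)$ be the least $j\ge i$ with $|b|\tau(i,j)\le\delta_1$. Then $i<j(i)\le i+n$, and $j(i)$ is nondecreasing in $i$. If $j=j(i)$, then $|b|\tau(i,j)\ge\delta_1e^{-C_2|\omega_j|}$. So if also $j=j(i')$ with $i'>i$, then $\theta^{i'-i}\ge e^{-C_2|\omega_j|}$. Each value $j$ is thus taken at most $C|\omega_j|$ times.

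By (P2), outside an exponentially small set, $\sum_m|\omega_m|\le Cn$ and the function $j(\cdot)$ takes at least $4c_2n$ values. Here $c_2>0$ does not depend on the later constants. Choose one $i$ for each value, and call the resulting pairs $(i,j)$ \emph{matched}. They increase strictly in both coordinates.

Call an index $i$ \emph{calm} if, for all $l\ge1$,
\begin{equation}\label{calm}
\sum_{|m-i|\le l}|\omega_m|\le A_1l,\qquad \sum_{|m-i|\le l,\ |\omega_m|>A_2}|\omega_m|\le\frac{\varepsilon l}{100}.
\end{equation}
By the weak type Hardy--Littlewood inequality, we can choose $A_1$ so that the first condition fails for at most $c_2n/2$ indices. We now fix
\[
k=\lceil20C_2A_1+20\rceil,
\]
which determines $C_k$ and $\varepsilon$ in Lemma \ref{smooth}. By the same inequality and (P2), we can choose $A_2\ge1$ so that, outside an exponentially small set, the second condition fails for at most $c_2n/2$ indices. Then at least $2c_2n$ matched pairs consist of two calm indices. We call these pairs calm.

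For a calm pair and $1\le l\le(j-i)/4$,
\begin{equation}\label{slow}
\tau(i,j)\ge e^{-C_2A_1(j-i)},\qquad\tau(i,j)\ge e^{-2C_2A_1l}\,\tau(i+l,j-l).
\end{equation}
In particular $j-i\ge cn$.

Choose an integer $l_0$ with $e^{l_0}\ge2e^{C_kA_2}$, and put $K=e^{kl_0}$. Take $\cF,c_0,n_0$ from Lemma \ref{tame}, and let $n_1$ be the largest number of letters of a word in $\cF$. Let $L\ge\max(3l_0,n_1,\log(1/c_0))$.

Call an arbitrary pair $(i,j)$ \emph{tame} if $W_{ij}$ is $K$-tame and has at least $n_0$ letters. Let $u,v$ be the words assigned to it by Lemma \ref{tame}. A tame pair is a \emph{half-hit} if $W_{ij}$ is preceded in $\omega$ by $u$. It is a \emph{hit} if, in addition, $W_{ij}$ is followed by $v$. By Lemma \ref{tame}(a),
\begin{equation}\label{hit}
\tau(i,j)\ge c_0H(W_{ij})\quad\text{at every hit.}
\end{equation}
The \emph{depth} of a calm pair $(i,j)$ is the least $l\ge0$ for which $(i+l,j-l)$ is a hit or $l=\lfloor(j-i)/4\rfloor$.

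\emph{Step 2: large depth forces many tame pairs.} Let a calm pair $(i,j)$ have depth $l\ge L$. We claim that the following event occurs.
\begin{quote}
$\mathcal E(i,j,l)$: among the pairs $(i+m,j-m)$ with $0\le m<l$, at least $l/(4l_0)$ are tame, and none is a hit.
\end{quote}
Put $H_m=H(W_{i+m,j-m})$. By \eqref{calm}, the positions $i+l$ and $j-l$ are $(A_2+\varepsilon l)$-mild. Note that $2e^{C_k(A_2+\varepsilon l)}\le e^{2l}$. We first show
\begin{equation}\label{lower}
H_0\ge e^{-(5C_2A_1+2)l}H_l .
\end{equation}
We have $H_0\ge\tau(i,j)$. If $(i+l,j-l)$ is a hit, \eqref{lower} follows from \eqref{slow} and \eqref{hit}. Otherwise $j-i\le5l$, so $H_0\ge e^{-5C_2A_1l}$, while $H_l\le e^{2l}$ by Lemma \ref{smooth}(a).

Call $m\in[0,l)$ \emph{admissible} if $i+m$ and $j-m$ are both $A_2$-mild. If $i+m$ is not, it lies within $|\omega_{m'}|/\varepsilon$ of an index $m'$ with $|\omega_{m'}|>A_2$. By \eqref{calm} we have $|\omega_{m'}|/\varepsilon\le|m'-i|/100$, so $|m'-i|\le2l$. Each such $m'$ excludes at most $3|\omega_{m'}|/\varepsilon$ values of $m$. By \eqref{calm} again, at most $6l/100$ values are excluded in total. The same holds at $j$. We can therefore choose admissible numbers $m_1<\dots<m_q$ such that, with $m_0=0$,
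\[
m_\nu-m_{\nu-1}\ge l_0,\qquad l/(2l_0)\le q\le l/l_0 .
\]

Lemma \ref{smooth}(b) gives $H_{m_q}\le e^{2l}H_l$ and $H_{m_{\nu-1}}\le e^{l_0}H_{m_\nu}$. If the pair $(i+m_\nu,j-m_\nu)$ is not tame, it gives the better bound
\[
H_{m_{\nu-1}}\le e^{l_0-kl_0}H_{m_\nu}.
\]
If this happens for $q'$ values of $\nu$, then $H_0\le e^{3l-kl_0q'}H_l$. Comparison with \eqref{lower} and the choice of $k$ yield $q'\le l/(4l_0)$. So at least $l/(4l_0)$ of the pairs are tame, as claimed.

\emph{Step 3: large depth is rare.} By (P1), every word of $\cF$ has conditional probability at least some $p>0$. Put $c_3=p/(8l_0n_1)$. Fix a triple with $n\le i$, $j\le3n$ and $L\le l\le(j-i)/4$. We split $\mathcal E(i,j,l)$ into two events.

In \emph{type 1}, fewer than $c_3l$ of the $l$ pairs are half-hits. Condition on the letters after place $i+l$, and reveal the others from right to left. Whether $(i+m,j-m)$ is tame is known once the letters after place $i+m$ are known. At a tame pair we make a trial, which succeeds if the pair is a half-hit, and then wait $n_1$ places. On the event of type 1, at least $l/(4l_0n_1)$ trials are made. By (P3) its conditional probability is at most $e^{-c_4l}$. The event depends only on the letters after place $i-n_1$. We attach to it the interval $(i-n_1,i+l]$.

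In \emph{type 2}, at least $c_3l$ of the pairs are half-hits. Condition on the letters up to place $j-l$, and reveal the others from left to right. At a half-hit we make a trial, which succeeds if the pair is a hit, and then wait $n_1$ places. On the event of type 2, at least $c_3l/n_1$ trials are made and all fail. So its conditional probability is also at most $e^{-c_4l}$. The event depends only on the letters up to place $j+n_1$. We attach to it the interval $(j-l,j+n_1]$.

The constant $c_4>0$ does not depend on $L$. Consider a fixed family of events of the same type with disjoint intervals. By successive conditioning, they all occur with probability at most $\exp(-c_4\sum l)$.

Suppose that at least $c_2n$ calm pairs have depth at least $L$. By Step 2, at least half of them give events of the same type, and the intervals of these events cover at least $c_2n/2$ integers. Each interval has length at most $2l$. By Vitali's lemma, some subfamily with disjoint intervals has $\sum l\ge c_2n/12$.

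This subfamily has at most $4n/L$ members. It is determined by its type and by three subsets of $[1,4n]$: the values of $i$, the values of $j$, and the values of $i+l$ (type 1) or $j-l$ (type 2). Indeed, all three increase along the subfamily. So the number of possible subfamilies is at most
\[
2\Big(\sum_{m\le4n/L}\binom{4n}{m}\Big)^3\le e^{c_2c_4n/24},
\]
once $L$ is fixed large enough. By the union bound, our supposition has probability at most $e^{-c_2c_4n/24}$. This bound does not involve $\delta_1$.

\emph{Step 4: conclusion.} Outside an exponentially small set, at least $c_2n$ calm pairs have depth $l<L$. For each of them $(i+l,j-l)$ is a hit. Put $W=W_{i+l,j-l}$. By \eqref{calm}, \eqref{slow} and \eqref{hit},
\[
e^{-C_2A_1}\delta_1\le|b|\tau(i,j)\le|b|N(W)\le|b|H(W)\le c_0^{-1}e^{2C_2A_1L}\delta_1 .
\]
Choose $\delta_1$ so that the right side is at most $1/(2C_1)$, and put $c_1=e^{-C_2A_1}\delta_1$. Then $W$ is good. These words have at least $c_2n/L$ different right ends $j-l$.
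\end{proof}

\section{Counting closed geodesics}\label{counting}

\subsection{Cancellation at high frequencies}
On $D$-Lipschitz functions we use the norm $\|f\|_b=\max(\sup|f|,\Lip_D(f)/|b|)$.

\begin{prop}[Dolgopyat estimate]\label{dolgopyat}
There are $C$ and $\kappa<1$ such that $\|\cL_b^m\|_b\le C|b|^C\kappa^m$ for all $m$ and all large $|b|$.
\end{prop}
\begin{proof}
Let $\|f\|_b\le1$ and $f_m=\cL_b^mf$. For a small $\delta_2\in(0,1/2)$ define
\[
G_0=1,\qquad G_m=\max\big(|f_m|^2,\,(1-\delta_2)\cL_0G_{m-1}\big).
\]
By Jensen's inequality, $|f_m|^2\le\cL_0G_{m-1}$. So $G_m=\chi_m\cL_0G_{m-1}$ with $1-\delta_2\le\chi_m\le1$.

\emph{Step 1: regularity.} There is $C_3\ge1$, independent of $b$ and $\delta_2$, such that
\begin{equation}\label{regular}
|f_m(\omega)-f_m(\omega')|\le C_3|b|D(\omega,\omega')\big(G_m(\omega)^{1/2}+G_m(\omega')^{1/2}\big).
\end{equation}
This is clear for $m=0$. In the sum for $f_{m+1}(\omega)-f_{m+1}(\omega')$, replace $p_a(\omega)$ and $p_a(\omega')$ by their minimum, and replace one of the two phase factors by the other. The error is at most
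\[
C|b|D(\omega,\omega')\big(\cL_0|f_m|(\omega)+\cL_0|f_m|(\omega')\big).
\]
Estimate what remains by \eqref{regular} at the points $a\omega,a\omega'$. Jensen's inequality and $\cL_0G_m\le2G_{m+1}$ then give \eqref{regular} for $m+1$ with the constant $\sqrt2\,(C+\theta C_3)$. This is at most $C_3$ if $C_3$ is large.

\emph{Step 2: every good word gives a gain.} We claim that $n_2$ and $\delta_2$ can be chosen, independently of $b$ and $f$, with the following property. If $m\ge n_2$ and $W$ is good, with assigned words $u,u',v,v'$, then $\chi_m=1-\delta_2$ on all of $[Wv]$ or on all of $[Wv']$.

Take $n_2>n_1$. Extend $u$ and $u'$ on the left, by repeating a fixed letter, to words $w$ and $w'$ with $n_2$ letters. The weights $p_w,p_{w'}$ are bounded below in terms of $n_2$. Suppose that $\chi_m(\omega)>1-\delta_2$, and put
\[
\overline G=\cL_0^{n_2}G_{m-n_2}(\omega),\qquad y_{\tilde w}=e^{-ib\sigma(\tilde w,\omega)}f_{m-n_2}(\tilde w\omega).
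\]
Then $|f_m(\omega)|^2=G_m(\omega)\ge(1-\delta_2)^{n_2}\overline G$. Since $f_m(\omega)$ is the mean of the $y_{\tilde w}$,
\[
\sum_{\#\tilde w=n_2}p_{\tilde w}(\omega)\Big(G_{m-n_2}(\tilde w\omega)-|y_{\tilde w}|^2+|y_{\tilde w}-f_m(\omega)|^2\Big)
=\overline G-|f_m(\omega)|^2\le n_2\delta_2\overline G .
\]
Here $G_{m-n_2}(\tilde w\omega)\ge|y_{\tilde w}|^2$. Hence, for $\tilde w\in\{w,w'\}$,
\begin{equation}\label{align}
y_{\tilde w}=(1+o(1))f_m(\omega)\neq0,\qquad G_{m-n_2}(\tilde w\omega)=(1+o(1))|y_{\tilde w}|^2,
\end{equation}
where $o(1)\to0$ uniformly as $\delta_2\to0$ with $n_2$ fixed.

If the claim fails, this applies both at some $\omega\in[Wv]$ and at some $\omega'\in[Wv']$. We have $|b|D(\tilde w\omega,\tilde w\omega')\le\theta^{n_2}$. So \eqref{regular} and \eqref{align} show that
\[
f_{m-n_2}(\tilde w\omega)/f_{m-n_2}(\tilde w\omega')=1+O(\theta^{n_2})\qquad(\tilde w\in\{w,w'\}).
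\]
Using \eqref{align} once more, we find $e^{ib\Delta}=1+O(\theta^{n_2})+o(1)$, where
\[
\Delta=\sigma(w,\omega)-\sigma(w',\omega)-\sigma(w,\omega')+\sigma(w',\omega').
\]
But Lemma \ref{tame}(b) and \eqref{sigma} give $c_0c_1\le|b\Delta|\le1$. This is a contradiction if first $n_2$ is taken large and then $\delta_2$ small.

\emph{Step 3: adding up the gains.} Let $n=\lceil\log|b|\rceil\ge n_2$. Since $\cL_0$ is dual to the shift,
\[
\int|f_{3n}|^2d\mu\le\int G_{3n}\,d\mu=\int\prod_{i=1}^{3n}\chi_i(\omega_{i+1}\omega_{i+2}\cdots)\,d\mu(\omega).
\]
Choose $n_3\ge n_1$ with $\theta^{n_3}<c_1$, and reveal the letters from left to right. When the letters seen so far end with a good word $W_{ij}$, where $n\le i\le3n$, take the least such $i$ and make a trial. It succeeds if the next letters spell the word $v$ or $v'$ given by Step 2 for $m=i$. Then wait $n_3$ places.

By \eqref{contract}, different trials have different values of $i$. Each success makes the $i$th factor equal to $1-\delta_2$. By Proposition \ref{good}, (P1) and (P3), there are at least $cn$ successes outside an exponentially small set. Therefore $\int|f_{3n}|^2d\mu\le Ce^{-cn}$.

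\emph{Step 4: the norm.} By \eqref{sigma}, for every $\tilde f$ and $m$,
\begin{equation}\label{LY}
\Lip_D(\cL_b^m\tilde f)\le C|b|\sup|\tilde f|+\theta^m\Lip_D(\tilde f).
\end{equation}
So the powers of $\cL_b$ are uniformly bounded, and $|f_{3n}|^2$ has norm $O(|b|)$ in $\cH$. The spectral gap of $\cL_0$ gives
\[
|f_{3n+m}|^2\le\cL_0^m|f_{3n}|^2\le Ce^{-cn}+C|b|e^{-cm}.
\]
Take $m$ to be a large multiple of $n$, and apply \eqref{LY} for $n$ further steps. We obtain an integer $C_4$ with $\|\cL_b^{C_4n}\|_b\le e^{-cn}$ for large $|b|$. Iterating this bound proves the proposition.
\end{proof}

\subsection{A zero-free strip}
\begin{thm}[Continuation of the zeta function]\label{zeta}
There is $\delta>0$ such that
\[
-\frac{\zeta'(s)}{\zeta(s)}-\frac1{s-h}
\]
extends holomorphically to $\re s>h-\delta$ and is bounded there by $C(1+|s|)^C$. In particular $\zeta$ extends to this half-plane without zeros, and its only pole there is a simple one at $h$.
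\end{thm}
\begin{proof}
In this proof $\kappa<1$ may change from line to line. Fix $\omega^0\in\Omega$ and put $l=\lfloor m/2\rfloor$. Write a word with $m$ letters as $w=uv$ with $\#u=l$. By \eqref{sigma} and the cocycle identity,
\[
\ell(w)=\sigma(u,vu\omega^0)+\sigma(v,u\omega^0)+O(\theta^l).
\]
Hence, for $\re s$ near $h$,
\begin{equation}\label{ruelle}
Z_m(s)=\sum_{\#u=l}\big(L_s^{m-l}e^{-s\sigma(u,\cdot)}\big)(u\omega^0)+O\big(|s|\theta^l\Lambda(\re s)^m\big).
\end{equation}
The function $e^{-s\sigma(u,\cdot)}$ is $O(e^{-|u|\re s})$, and its $D$-Lipschitz constant is $O(|s|e^{-|u|\re s})$. For large $|b|$, Proposition \ref{dolgopyat} therefore gives
\begin{equation}\label{line}
|Z_m(h+ib)|\le C(1+|b|)^C\kappa^m .
\end{equation}

Next fix $b\ne0$. On $\cH$, the operator $\cL_b$ has spectral radius at most $1$ and essential spectral radius less than $1$ (\cite{AaDe}). Suppose that it has an eigenfunction $f$ with eigenvalue $e^{i\alpha}$, $\alpha\in\mathbb R$. Then $|f|\le\cL_0|f|$, so $|f|$ is constant. It follows that $e^{-ib\sigma(w,\omega)}f(w\omega)=e^{i\alpha\#w}f(\omega)$, and hence $e^{-ib\ell(w)}=e^{i\alpha\#w}$, for all words $w$. Thus $|Z_m(h+ijb)|=Z_m(h)\ge c$ for all integers $j$ and all $m\geq1$. This contradicts \eqref{line} for large $j$. So the spectral radius is less than $1$. By \eqref{ruelle} and compactness, \eqref{line} holds on $|b|\ge b_0$ for every $b_0>0$, with constants depending on $b_0$.

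For $s$ in a small disc around $h$, perturbation theory gives
\[
L_s^mf=\Lambda(s)^m\nu_s(f)\psi_s+O(\kappa^m\|f\|_{\cH}),
\]
where $L_s\psi_s=\Lambda(s)\psi_s$, $\nu_s\in\cH^*$ and $\nu_s(\psi_s)=1$. The resulting main term in \eqref{ruelle} is
\[
\Lambda(s)^{m-l}\,\nu_s\Big(\sum_{\#u=l}e^{-s\sigma(u,\cdot)}\psi_s(u\omega^0)\Big).
\]
Replacing $\psi_s(u\omega^0)$ by $\psi_s(u\,\cdot)$ changes the inner sum by $O(\theta^l\Lambda(\re s)^l)$ in $\cH$, and turns it into $\Lambda(s)^l\psi_s$. So $Z_m(s)=\Lambda(s)^m+O(\kappa^m)$ on a smaller disc. By Lemma \ref{coding}, $\log\zeta(s)+\log(1-\Lambda(s))$ extends holomorphically to this disc. Since $\Lambda'(h)\ne0$, the assertion holds near $h$.

Fix $b_0$ much smaller than the radius of that disc. We have $|Z_m(s)|\le C^m$ for $\re s\ge(h+h_0)/2$. Apply the two-constants theorem to $Z_m$ on half-discs of a fixed small radius, centered at $h+ib$ with $|b|\ge2b_0$. On the diameter we use \eqref{line}, and on the arc the bound $C^m$. The harmonic measure of the arc tends to zero at the center. So there is $\delta>0$, independent of $b$ and $m$, such that
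\[
|Z_m(s)|\le C(1+|s|)^C\kappa^m\qquad(|\re s-h|\le2\delta,\ |\operatorname{Im}s|\ge2b_0).
\]
By Lemma \ref{coding}, $\log\zeta$ extends holomorphically to this region with a polynomial bound. It is bounded for $\re s\ge h+\delta$. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Proof of the main result}
\begin{thm}[Exponential error term for closed geodesics]\label{main}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension at least two and of rank one. Suppose that $M$ has nonpositive curvature or, more generally, no focal points. Then there is $\delta>0$ such that
\[
P_t=\li(e^{ht})+O\big(e^{(h-\delta)t}\big)\qquad(t\to\infty).
\]
The same formula holds for the number of oriented primitive regular closed geodesics of length at most $t$.
\end{thm}
\begin{proof}
Let $\Pi(t)=\sum_{j\ell(\gamma)\le t}\ell(\gamma)$, where $j\ge1$ and $\gamma$ is primitive and regular. Then $-\zeta'/\zeta(s)=\int e^{-sx}d\Pi(x)$ for $\re s>h$. For $0<y<1$ choose a smooth function $\chi$ with
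\[
\mathbf 1_{[1,t]}\le\chi\le\mathbf 1_{[0,t+y]},\qquad\chi^{(m)}=O_m(y^{-m}).
\]
Its transform $\hat\chi(s)=\int\chi(x)e^{sx}dx$ is $O_m\big((y|s|)^{-m}e^{t\re s}\big)$ for $h/2\le\re s\le h+1$. Take $\delta<h$ as in Theorem \ref{zeta}, and move the line of integration to $\re s=h-\delta/2$. This gives
\begin{align*}
\int\chi\,d\Pi&=\frac1{2\pi i}\int_{\re s=h+1}-\frac{\zeta'(s)}{\zeta(s)}\,\hat\chi(s)\,ds\\
&=\frac{e^{ht}}h+O\big(1+ye^{ht}+y^{-C}e^{(h-\delta/2)t}\big).
\end{align*}
The left side lies between $\Pi(t)-O(1)$ and $\Pi(t+y)$. Apply this at $t$ and at $t-y$, with $y=e^{-\delta't}$ for a small $\delta'>0$. We get
\[
\Pi(t)=e^{ht}/h+O\big(e^{(h-\delta')t}\big).
\]

By (F5) and $h_0>h/2$, the terms with $j\ge2$ contribute $O(e^{h_0t})$. Partial summation now shows that the number of primitive regular closed geodesics of length at most $t$ is
\[
\int_1^t\frac{e^{hx}}x\,dx+O\big(e^{(h-\delta)t}\big)=\li(e^{ht})+O\big(e^{(h-\delta)t}\big),
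\]
for a smaller $\delta\le h-h_0$. By (F2), a regular closed geodesic is the only closed geodesic in its homotopy class. The non-primitive regular classes number $O(e^{h_0t})$, and so do the singular classes by Lemma \ref{coding}. The formula for $P_t$ follows.
\end{proof}

\end{document}
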